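\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sT}{\mathcal{T}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sZ}{\mathcal{Z}}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
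\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}
\newcommand{\id}{\mathrm{id}}

\title[Matsusaka's theorem and transcendental classes]{Matsusaka's big theorem fails for transcendental $(1,1)$-classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct closed symplectic manifolds whose symplectic form is K\"ahler for infinitely many
pairwise deformation inequivalent complex structures. Thus Matsusaka's big theorem does not
extend from ample line bundles to K\"ahler classes.
\end{abstract}

\maketitle

\section{Introduction}

Many of the basic theorems on ample line bundles have turned out to hold for arbitrary K\"ahler classes.
The Nakai-Moishezon criterion was extended by Demailly and P\u{a}un \cite{DP04}. The transcendental
basepoint-free theorem, conjectured in \cite{FT18}, was obtained by H\"oring \cite{Hor18} for adjoint classes
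$K_X+\omega$ on threefolds, and by Hacon and Xie \cite{HX26} in general. Tosatti \cite{Tos26} proved the
Morse inequality for a difference of nef classes.

All these results concern one manifold at a time. In the projective setting one also has effective versions,
and with them the finiteness theorem on which moduli theory rests: by Matsusaka's big theorem \cite{Mat72},
polarised manifolds with a given Hilbert polynomial form a bounded family. For a K\"ahler class
it is natural to fix the underlying symplectic manifold, as Fujiki and Schumacher do in their construction
of moduli spaces \cite{FS88}. This determines the topology, the Chern classes and all intersection numbers,
so the following is a weak form of a transcendental Matsusaka theorem.

\begin{question} \label{question}
Let $(M,\omega)$ be a closed symplectic manifold. Do the complex structures on $M$ for which $\omega$ is a
K\"ahler form fall into finitely many deformation classes?
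\end{question}

The answer is positive if $[\omega]$ is rational, by Matsusaka's theorem, and in complex dimension two \cite{FM94}.
One also has finiteness under uniform bounds on the Ricci curvature, the diameter and the volume
\cite[Thm.1.8]{NC26}. There can be more than one deformation class \cite{Man01, Cat09}, but in these examples
$[\omega]$ is the canonical class, so their number is finite. We show that the answer to Question \ref{question}
is negative, and that it can depend on nothing but the rationality of one period.

\begin{theorem} \label{theoremmain}
For every sufficiently large $n$ there exists a projective manifold $F$ of dimension $n-1$, with a K\"ahler form
$\omega_F$ whose class is rational, such that the following holds. For $\lambda>0$ set
$$
M_\lambda := (\R^2/\Z^2,\ \lambda\, dx_1\wedge dx_2) \times (F,\omega_F).
$$
Then the K\"ahler structures on $M_\lambda$ fall into finitely many deformation classes if and only if
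$\lambda$ is rational.
\end{theorem}

In particular the moduli space of \cite{FS88} can have infinitely many connected components.
The deformations in the theorem need not preserve the class of the symplectic form, and they may
pass through manifolds that are not K\"ahler. The examples themselves are projective:

\begin{theorem} \label{theoremexamples}
Let $M_\lambda$ be as above, with $\lambda$ irrational. Then there exist projective manifolds $X_m$ with K\"ahler
forms $\omega_m$, for $m \geq 1$, such that
\begin{enumerate}[\rm (a)]
\item $(X_m,\omega_m)$ is symplectomorphic to $M_\lambda$;
\item the adjoint class $K_{X_m}+n[\omega_m]$ is K\"ahler;
\item if $m\neq m'$, the complex manifolds $X_m$ and $X_{m'}$ are not deformation equivalent.
\end{enumerate}
\end{theorem}

In the language of \cite{HX26}, the generalised pairs $(X_m, n\omega_m)$ are smooth log canonical models,
all with the same numerical invariants, and no bounded family contains them.

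The construction has two parts. The first one is elementary. An irrational linear symplectic form on the
four-torus is K\"ahler for complex structures that fibre over a fixed elliptic curve $E$, with fibres of
arbitrarily small area. The base then has arbitrarily large area, which leaves room to pull back a topologically
trivial projective bundle by isogenies of arbitrarily large degree without changing the symplectic manifold.

The difficulty is that such bundles tend to deform to the trivial bundle, and no symplectic invariant can
prevent this. We therefore use a bundle on $E\times E^4$ built from the Ceresa cycle of the Fermat quartic.
Restricting it to a loop in $E$ gives a loop of holomorphic bundles on $E^4$. This loop is topologically trivial,
but using a theorem of Bloch \cite{Blo84} we show that it has infinite order in a group defined by algebraic
families of bundles. We then prove that the subgroup generated by these loops is a deformation invariant, up to
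the action of a finite group, and that it remembers the isogeny.

The group in question is a simple substitute for the semi-topological $K$-group $K_1^{\rm sst}(E^4)$ of Friedlander
and Walker \cite{FW05}. The idea of obtaining such classes by multiplying a cycle in the Griffiths group with a
loop on a curve is due to Hu, who used it in Lawson homology (\cite{Hu06}, \cite[Sect.10.3]{Hu26}).
Our treatment of non-K\"ahler limits adapts Catanese's argument for complex tori \cite{Cat04}.

Our examples are uniruled and have infinite fundamental group, and we have not tried to estimate $n$.
We do not know the answer to Question \ref{question} for simply connected manifolds, nor for the
non-uniruled manifolds considered in \cite{Fuj84}.

\section{Definitions and terminology}

A {\em K\"ahler structure} on a symplectic manifold $(M,\omega)$ is an integrable complex structure for which
$\omega$ is a K\"ahler form. {\em Deformation equivalence} of compact complex manifolds is the equivalence
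relation generated by being fibres of a proper holomorphic submersion over a disc. One obtains the same relation
by allowing any connected complex space as a base. We write $K_0$ for the Grothendieck group of vector
bundles, and $\PP(V)$ for the bundle of lines in $V$.

Throughout the paper we set
$$
E := \C/\Z[i], \qquad A := E^4, \qquad B := E\times A .
$$
We denote by $\sigma$ the multiplication by $i$ on $A$, and also the automorphism $\id_E\times\sigma$ of $B$.
The group of automorphisms of $A$ fixing the origin is $\GL_4(\Z[i])$, and $\sigma\in\SL_4(\Z[i])$.
The curve $E$ and its endomorphisms are defined over $\Q(i)$.

Let $u$ be the multiplication by $2+i$ on $E^d$. It acts on $H^{p,q}(E^d)$ by $(2+i)^p(2-i)^q$, and these numbers
are pairwise distinct. Hence there is a polynomial $P_d$ with rational coefficients such that $P_d(u^*)$ is the
projector of $H^*(E^d,\Q)$ onto the Hodge substructure $N_d$ given by
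$$
N_d\otimes\C = H^{d,0}(E^d)\oplus H^{0,d}(E^d).
$$
In particular $N_{d,\ell}:=N_d\otimes\Q_\ell$ is a direct summand of $\ell$-adic cohomology as a Galois module.
The group $\SL_d(\Z[i])$ commutes with $u$ and acts trivially on $N_d$.

Let $k\subset\C$ be a finitely generated field with absolute Galois group $G_k$, let $Y$ be a quasi-projective
$k$-scheme, and set $\bar Y:=Y_{\bar k}$. An element of $K_0(Y)$ has a Chern character with components
$\ch_p$ in the continuous \'etale cohomology groups $H^{2p}(Y,\Q_\ell(p))$ \cite{Jan88}. The Hochschild-Serre
spectral sequence defines the $\ell$-adic Abel-Jacobi map
$$
\AJ : \ker\big(H^{2p}(Y,\Q_\ell(p))\to H^{2p}(\bar Y,\Q_\ell(p))\big) \longrightarrow
H^1\big(G_k,H^{2p-1}(\bar Y,\Q_\ell(p))\big),
$$
which is compatible with pull-backs and products. If $Y$ is smooth and projective, it applies to the class of a
homologically trivial cycle. A nonzero element of the target remains nonzero over every finitely generated
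extension $k'$ of $k$, because the image of $G_{k'}$ in $G_k$ is open. Our arithmetic input is the following result.

\begin{theorem} \label{theorembloch} {\rm (\cite{Blo84}, see also \cite[Sect.4]{ELS24})}
Let $C$ be the Fermat quartic $x^4+y^4=1$ over $\Q$, embedded in its Jacobian $J$ by means of the point $o=(1,0)$.
There is a prime $\ell$ such that
$$
\AJ\big(C-(-1)_*C\big)\neq 0 \quad\mbox{in}\quad H^1\big(G_\Q,H^3(\bar J,\Q_\ell(2))\big).
$$
\end{theorem}

We fix this prime $\ell$.

\begin{lemma} \label{lemmacycle}
There exist a number field $k_0\supset\Q(i)$ and a homologically trivial cycle $z$ of codimension two on $E^3$,
defined over $k_0$, such that $\AJ(z)$ is a nonzero element of $H^1(G_{k_0},N_{3,\ell}(2))$.
\end{lemma}

\begin{proof}
The divisor $4o$ is canonical. So an automorphism of $C$ induces an automorphism of $J$ that maps $C\subset J$ to a
translate by a $4$-torsion point. Hence $z':=[4]_*(C-(-1)_*C)$ is invariant under the automorphisms
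$(x,y)\mapsto(i^ax,i^by)$. Moreover $\AJ(z')\neq0$, since $[4]_*$ is invertible on cohomology.

These automorphisms form a group $(\Z/4)^2$, which acts on the basis $dx/y^3$, $x\,dx/y^3$, $dx/y^2$ of $H^{1,0}(C)$
by the characters
$$
\chi_1=(1,1),\qquad \chi_2=(2,1),\qquad \chi_3=(1,2).
$$
Their sum is zero, so $H^{3,0}(J)$ is invariant and the characters occurring in $H^{2,1}(J)$ are of the form
$-\chi_j-\chi_{j'}$. None of these is zero. Thus the invariant part of $H^3(J,\C)$ is $H^{3,0}\oplus H^{0,3}$.
It is classical that $J$ is isogenous to $E^3$ over a number field, and we take for $z$ the image of $z'$ under
an isogeny.
\end{proof}

\section{Loops of vector bundles}

Write $B=(E\times E)\times E^3$ and let $\Delta\subset E\times E$ be the diagonal. Then $\Delta\times z$ is a
homologically trivial cycle of codimension three on $B$.

\begin{lemma} \label{lemmabundle}
For every sufficiently large $r$ there is a vector bundle $V$ of rank $r$ on $B$, defined over $k_0$, with the
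following properties.
\begin{enumerate}[\rm (a)]
\item The line bundle $\det V$ is trivial, and for some $c\neq0$ we have
$$
\ch(V)=r+c\sum_{j=0}^3(\sigma^j)^*(\Delta\times z) \quad\mbox{in } \CH^*(B)_\Q .
$$
\item There are a $C^\infty$-trivialisation $V\simeq B\times\C^r$ and a permutation matrix $\rho$ with $\rho^4=1$
such that $(b,v)\mapsto(\sigma b,\rho v)$ is a holomorphic automorphism of $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Chern character is an isomorphism with rational coefficients, so there is a $\xi\in K_0(B_{k_0})$ with
$\ch(\xi)=c\,(\Delta\times z)$ and $c\neq 0$. Replacing $\xi$ by a multiple, we can assume that $\det\xi$ is trivial.

We claim that $\xi=[V_0]-r_0$ for a vector bundle $V_0$ of rank $r_0$. It is enough to write $-[V']$ in the form
$[V'']-r''$ for every vector bundle $V'$. If $H$ is sufficiently ample, there are exact sequences of vector bundles
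$$
0\to U\to (H^{-1})^{\oplus b}\to V'\to 0, \qquad 0\to H^{-1}\to\sO^{\oplus a}\to U'\to 0,
$$
and they give $-[V']=[U]+b[U']-ab$. This proves the claim.

The topological $K$-theory of a torus has no torsion, and $\ch(\xi)$ is zero in cohomology. So after adding a
trivial summand, $V_0$ admits a $C^\infty$-trivialisation. For $r\geq4r_0$ set
$$
V:=\bigoplus_{j=0}^3(\sigma^j)^*V_0\ \oplus\ \sO^{\oplus (r-4r_0)},
$$
with the induced trivialisation, and let $\rho$ permute the first four summands cyclically.
\end{proof}

We fix such a bundle $V$ and set $W:=\Sym^r V^*$. If $\psi^j$ denotes the Adams operations, then
$$
\sum_{s\geq0}\ch(\Sym^sV^*)\,t^s=\exp\Big(\sum_{j\geq1}\ch(\psi^jV^*)\frac{t^j}{j}\Big)
=(1-t)^{-r}\Big(1-\ch_3(V)\sum_{j\geq1}j^2t^j\Big).
$$
Hence there is a rational number $c'\neq0$ such that
\begin{equation} \label{chW}
\ch_3(W)=c'\sum_{j=0}^3(\sigma^j)^*(\Delta\times z).
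\end{equation}

\begin{definition}
Consider the pairs $(S,\xi)$ where $S$ is a quasi-projective scheme over $\C$ and $\xi\in K_0(S\times A)$.
We denote by $\GG$ the quotient of
$$
\bigoplus_{(S,\xi)}H_1(S(\C),\Q)
$$
by the relations
\begin{equation} \label{relations}
[S',(f\times g)^*\xi,\gamma]=[S,\xi,f_*\gamma],
\end{equation}
where $f:S'\to S$ is a morphism, $g\in\SL_4(\Z[i])$ and $\gamma\in H_1(S'(\C),\Q)$.
Here $[S,\xi,\gamma]$ is the class of $\gamma$, placed in the summand indexed by $(S,\xi)$.
\end{definition}

The group $\GL_4(\Z[i])$ acts on $\GG$ by pulling back $\xi$. This action factors through the determinant, so
\begin{equation} \label{orderfour}
g^4=\id_\GG\qquad\mbox{for all } g\in\GL_4(\Z[i]).
\end{equation}

\begin{proposition} \label{propositioninjective}
The map $H_1(E,\Q)\to\GG$ given by $\gamma\mapsto[E,W,\gamma]$ is injective.
\end{proposition}

\begin{proof}
Suppose that some $\gamma\neq0$ is in the kernel. Then finitely many pairs $(S_a,\xi_a)$, including $(E,W)$,
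and finitely many of the relations \eqref{relations} suffice to kill $\gamma$. Let $f_b:S'_b\to S_{a(b)}$ be the
morphisms in these relations. They define a map
$$
d: H':=\bigoplus_bH_1(S'_b,\Q)\longrightarrow H:=\bigoplus_aH_1(S_a,\Q),\qquad \delta\mapsto\delta-(f_b)_*\delta,
$$
whose image contains $\gamma$. Now $d$ is a morphism of mixed Hodge structures and $H_1(E,\Q)$ is simple, so
\begin{equation} \label{inimage}
H_1(E,\Q)\subset\im d .
\end{equation}
Choose a finitely generated field $k$ with $k_0\subset k\subset\C$ over which all these schemes, morphisms and
classes, and the equalities between the classes, are defined. For $(E,W)$ we use the given model.
Write $G=G_k$ and $N=N_{4,\ell}$. After tensoring with $\Q_\ell$, the map $d$ is $G$-equivariant.

\smallskip
{\em Step 1. An extension class.}
Let $(S,\xi)$ be one of our pairs, and consider
$$
P_4(u^*)\ch_3(\xi)\in H^6(S\times A,\Q_\ell(3)),
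$$
where $u$ acts on the factor $A$. The corresponding class in singular cohomology lies in $H^2(S,\Q)\otimes N_4$.
It is of type $(3,3)$, in the sense that it defines a morphism of mixed Hodge structures from $\Q(-3)$
\cite[Sect.9.1]{Del74}. The Hodge types $(p,q)$ of $H^2(S,\Q)$ satisfy $p,q\geq0$ \cite[Thm.8.2.4]{Del74}, so every
type $(p,q)$ of $H^2(S,\Q)\otimes N_4$ has $p\geq4$ or $q\geq4$. Hence the class vanishes in the cohomology of
$\bar S\times\bar A$. We can thus apply $\AJ$, followed by the projector $P_4(u^*)$, and obtain
$$
e(S,\xi)\in H^1\big(G,H^1(\bar S,\Q_\ell)\otimes N(3)\big)=\Ext^1_G\big(H_1(S,\Q_\ell),N(3)\big).
$$
An element $g\in\SL_4(\Z[i])$ commutes with $u$ and acts trivially on $N$. Therefore
$$
e(S',(f\times g)^*\xi)=f^*e(S,\xi).
$$
So the classes $e(S_a,\xi_a)$ define an element $e\in\Ext^1_G(H\otimes\Q_\ell,N(3))$ with $d^*e=0$.

\smallskip
{\em Step 2. We have $e(E,W)=0$.}
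By \eqref{inimage} it is enough to show that $e$ vanishes on $\im d$. In view of the exact sequence
$$
\Hom_G(\ker d\otimes\Q_\ell,N(3))\to\Ext^1_G(\im d\otimes\Q_\ell,N(3))\to\Ext^1_G(H'\otimes\Q_\ell,N(3))
$$
we only have to check that the first group is zero. The dual of $N(3)$ is $N(1)$, so it suffices to show that
$N(1)$ has no simple subquotient in common with any $H^1(\bar S'_b,\Q_\ell)$.

Spread out over a suitable finitely generated subring of $k$, and consider the geometric Frobenius at a closed
point of large residue characteristic $p\equiv1 \bmod 4$. The curve $E$ has ordinary reduction there, so the
eigenvalues on $H^1(\bar E,\Q_\ell)$ are coprime non-units $\pi,\bar\pi$ of $\Z[i]$. The eigenvalues on $N(1)$ are
$\pi^3/\bar\pi$ and $\bar\pi^3/\pi$, and neither is an algebraic integer.

On the other hand, by taking a smooth proper hypercovering and normal crossings compactifications, we see that
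$H^1(\bar S'_b,\Q_\ell)$ is an iterated extension of subquotients of modules $H^0(\bar Y,\Q_\ell)$,
$H^1(\bar Y,\Q_\ell)$ and $H^0(\bar Y,\Q_\ell(-1))$, with $Y$ smooth and projective. On all of these the eigenvalues
are algebraic integers. Hence $e(E,W)=0$.

\smallskip
{\em Step 3. We have $e(E,W)\neq0$.}
Since $\sigma$ acts trivially on $N$, formula \eqref{chW} shows that $e(E,W)$ is $4c'$ times the image of $\AJ(z)$
under the map induced by
$$
\phi:N_{3,\ell}(2)\longrightarrow H^1(\bar E,\Q_\ell)\otimes N(3),\qquad x\mapsto P_4(u^*)([\Delta]\otimes x).
$$
We compute $\phi$ in complex cohomology. Let $w$ be the coordinate on $E$, and let $\Omega_d$ be the holomorphic
volume form on $E^d$. The component of $[\Delta]$ in $H^1\otimes H^1$ is a nonzero multiple of
$dw\otimes d\bar w-d\bar w\otimes dw$. So, up to nonzero factors,
$$
\phi(\Omega_3)=d\bar w\otimes\Omega_4,\qquad \phi(\bar\Omega_3)=dw\otimes\bar\Omega_4 .
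$$
Thus $\phi$ is injective, and $N_{5,\ell}(3)$ is a $G$-stable complement to its image. Hence $\phi$ is injective on
$H^1(G,-)$, and $e(E,W)\neq0$ by Lemma \ref{lemmacycle}. This contradicts Step 2.
\end{proof}

The tori that appear when we deform our examples are not algebraic, so we need to attach elements of $\GG$ to
analytic families. Let $\Sigma$ be either the circle $\R/\Z\subset\C/\Z$, or its product with a closed disc in $\C$.
This is a semianalytic Stein compact set. The ring $R=\sO(\Sigma)$ of germs of holomorphic functions along
$\Sigma$ is noetherian \cite{Fri67}, and its maximal ideals are the points of $\Sigma$. By relative GAGA
(see \cite[App.C]{AT19}), germs of coherent sheaves along $\Sigma\times A$ are the same as coherent sheaves on
$\Spec R\times A$, and vector bundles correspond to vector bundles. In particular every such germ is a
quotient of a vector bundle. As the ambient space is smooth, it has a finite resolution by vector bundles.

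Let $\sE$ be a bounded complex with coherent cohomology on a neighbourhood of $\Sigma\times A$. By what precedes,
the alternating sum of its cohomology sheaves is a class in
$$
K_0(\Spec R\times A)=\varinjlim K_0(\Spec R_0\times A),
$$
where $R_0$ runs over the finitely generated $\C$-subalgebras of $R$. Represent this class by
$\xi\in K_0(S\times A)$, with $S=\Spec R_0$. Evaluation of functions gives a continuous map $\Sigma\to S(\C)$.
Let $\gamma$ be the image of the class of $\R/\Z$, and set
$$
\nu(\sE):=[S,\xi,\gamma]\in\GG .
$$
The system of subalgebras is filtered, so by \eqref{relations} this does not depend on $(S,\xi)$.
The construction commutes with the action of $\GL_4(\Z[i])$. From now on all pull-backs of complexes are derived.

\begin{lemma} \label{lemmanu}
\begin{enumerate}[\rm (a)]
\item Let $D$ be a disc and $\sE$ a bounded complex with coherent cohomology on $\C/\Z\times D\times A$.
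Let $\sE_t$ be its pull-back to $\C/\Z\times\{t\}\times A$. Then $\nu(\sE_t)$ does not depend on $t$.
\item For a holomorphic map $f:\C/\Z\to E$ we have
$$
\nu((f\times\id_A)^*W)=[E,W,f_*[\R/\Z]].
$$
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\Sigma$ be the product of $\R/\Z$ with a closed disc in $D$, and let $(S,\xi)$ represent $\sE$ along
$\Sigma$. For $t$ in the closed disc, the class of $\sE_t$ is the image of the class of $\sE$ under the restriction
$\sO(\Sigma)\to\sO(\R/\Z\times\{t\})$. Indeed both sides are additive in $\sE$, and they agree for vector bundles.
By \eqref{relations} we get $\nu(\sE_t)=[S,\xi,\gamma_t]$, where $\gamma_t$ is the image of $\R/\Z\times\{t\}$ in
$S(\C)$. These loops are all homotopic.

(b) Embed $E$ in $\PP^2$. Near $\R/\Z$ the map $f$ is given by three holomorphic functions without common zero.
They generate the unit ideal of $R=\sO(\R/\Z)$, so they define a morphism $\Spec R\to E$. It factors through some
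$\Spec R_0$, and we conclude by \eqref{relations}.
\end{proof}

\section{Deformations in the large}

Let $\Pi$ be the group of affine transformations of $\R^4\times\C^4$ generated by the lattice
$\Lambda=\Z^4\oplus\Z[i]^4$ and by
$$
(x_1,x_2,x_3,x_4,w)\mapsto(x_1,x_2,x_3+\tfrac14,x_4,iw).
$$
We have $\Pi/\Lambda\simeq\Z/4$. The subgroup $\Lambda$ is characteristic, since it consists of the elements with
finitely many conjugates. So a manifold $X$ with $\pi_1(X)\simeq\Pi$ has a canonical cyclic cover $\tilde X\to X$ of
degree four.

\begin{definition}
A connected compact complex manifold $X$ is {\em admissible} if $\pi_1(X)\simeq\Pi$ and there is a surjective
holomorphic map $\varphi:\tilde X\to T\times A$, with $T$ a complex torus of dimension two, such that
\begin{enumerate}
\item $\varphi$ induces an isomorphism $H_1(\tilde X,\Z)\simeq H_1(T,\Z)\oplus H_1(A,\Z)$;
\item a generator $s$ of the Galois group of $\tilde X\to X$ acts on this sum by $\id\oplus\sigma$;
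\item the general fibre of $\varphi$ is $\PP^{r-1}$.
\end{enumerate}
For $\gamma\in H_1(T,\Z)$ let $j_\gamma:\C/\Z\to T$ be the holomorphic homomorphism that maps the class of
$\R/\Z$ to $\gamma$. We set
$$
I(X,\varphi):=\Big\{\,\nu\big((j_\gamma\times\id_A)^*R\varphi_*K_{\tilde X}^{-1}\big)\ \Big|\
\gamma\in H_1(T,\Z)\,\Big\}\subset\GG .
$$
\end{definition}

The purpose of the group action is to keep the factor $A$ from deforming. The torus $T$ is free to move.

For a compact complex manifold $Y$ let $Z(Y)$ be the space of closed holomorphic one-forms. The sequence
$0\to\C\to\sO_Y\to d\sO_Y\to0$ shows that
\begin{equation} \label{closedforms}
Z(Y)=\ker\big(H^1(Y,\C)\to H^1(Y,\sO_Y)\big).
\end{equation}
Pluriharmonic functions on $Y$ are constant, so $Z(Y)\cap\overline{Z(Y)}=0$ in $H^1(Y,\C)$. Hence
$\dim Z(Y)\leq b_1(Y)/2$. If equality holds, integration from a base point defines the Albanese map onto a subset
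of the torus $Z(Y)^*/H_1(Y,\Z)$. In particular the map $\varphi$ of an admissible manifold is an Albanese map of
$\tilde X$.

\begin{lemma} \label{lemmachoice}
Let $X$ be admissible. Up to the action of $\GL_4(\Z[i])$, the set $I(X,\varphi)$ does not depend on $\varphi$.
\end{lemma}

\begin{proof}
Two choices of $\varphi$ differ by a translation and an isomorphism of tori. Every translation is joined to the
identity by a holomorphic disc of translations, so by Lemma \ref{lemmanu}(a) it does not change $I(X,\varphi)$.
The subgroups $H_1(T,\Z)=\ker(s-1)$ and $H_1(A,\Z)=\ker(s^2+1)$ do not depend on the generator $s$. Hence the
isomorphism is the product of an isomorphism between the two-dimensional factors, which does not change the set,
and an element of $\GL_4(\Z[i])$.
\end{proof}

We write $I(X)$ for the $\GL_4(\Z[i])$-orbit of the set $I(X,\varphi)$.

\begin{proposition} \label{propositiondeformation}
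Let $X$ be admissible, and let $X'$ be a compact complex manifold that is deformation equivalent to $X$.
Then $X'$ is admissible and $I(X')=I(X)$.
\end{proposition}

\begin{proof}
It is enough to consider a family $(X_t)_{t\in D}$ over a disc, with $X_0=X$. The covers $\tilde X_t$ form a
family $f:\tilde\sX\to D$ on which $s$ acts. We identify all the groups $H_1(\tilde X_t,\Z)$ with
$H_1(T,\Z)\oplus H_1(A,\Z)$, which has rank twelve.

\smallskip
{\em Step 1. Closed one-forms.}
The natural meromorphic map
$$
\tilde X\dashrightarrow{\rm Proj}\big(\Sym\varphi_*K_{\tilde X}^{-1}\big)
$$
over $T\times A$ embeds the general fibre of $\varphi$, so it is bimeromorphic onto its image. The target is
projective over a torus, hence K\"ahler. Thus $\tilde X$ is in the Fujiki class, and the Hodge decomposition gives
$h^1(\tilde X,\sO)=6$. By semicontinuity and \eqref{closedforms} we have $\dim Z(\tilde X_t)=6$ for general $t$.
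So the torsion-free coherent sheaf
$$
\sZ:=\ker\big(d:f_*\Omega^1_{\tilde\sX/D}\to f_*\Omega^2_{\tilde\sX/D}\big)
$$
is locally free of rank six. A local section of $\sZ$ that vanishes on $\tilde X_{t_0}$ is divisible by $t-t_0$ in
$f_*\Omega^1_{\tilde\sX/D}$, and the quotient is again closed. Therefore the fibre of $\sZ$ at $t_0$ injects into
$Z(\tilde X_{t_0})$. For reasons of dimension the two spaces are equal, for every $t_0\in D$.

\smallskip
{\em Step 2. The relative Albanese map.}
The automorphism $s$ has finite order, so its eigenvalues on the fibres of $\sZ$ are constant. They are $1$ with
multiplicity two, and $i$ with multiplicity four. The period map
$$
H_1(T,\R)\oplus H_1(A,\R)\longrightarrow Z(\tilde X_t)^*
$$
is an $s$-equivariant isomorphism of real vector spaces. So it maps the two summands onto the two eigenspaces.
On $H_1(A,\R)$ it is complex linear, because $s=\sigma$ is the complex structure of $A$. Hence the Albanese torus of
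$\tilde X_t$ is $T_t\times A$, where the tori $T_t$ form a holomorphic family $\sT\to D$.

Every point of $D$ lies in a disc $D'\subset D$ over which $f$ has a holomorphic section. Integrating from this
section we obtain a holomorphic map
$$
\Phi:\tilde\sX|_{D'}\longrightarrow\sT|_{D'}\times A .
$$
Its restrictions $\varphi_t:\tilde X_t\to T_t\times A$ satisfy (1) and (2). A different section changes them by
translations.

\smallskip
{\em Step 3. The general fibre.}
The intersection number $\varphi_t^*[{\rm pt}]\cdot c_1(\tilde X_t)^{r-1}$ does not depend on $t$, and it is nonzero
for $t=0$. So every $\varphi_t$ is surjective.

Suppose that (3) holds for one $t\in D'$. The regular values of $\Phi$ form the complement of a proper analytic
subset. This set is connected, and by Sard's theorem it meets every $T_t\times A$. Over it $\Phi$ is a proper
submersion, one fibre of which is $\PP^{r-1}$. The fibres over a dense Zariski open subset are then Fano manifolds
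of index $r$, hence projective spaces. By Siu's theorem that a smooth limit of projective spaces is a projective
space \cite{Siu89}, all the fibres over regular values are $\PP^{r-1}$. So (3) holds for every $t\in D'$.
Since $D$ is connected, all the $X_t$ are admissible.

\smallskip
{\em Step 4. The invariant.}
The complex $R\Phi_*K^{-1}_{\tilde\sX/D}$ is bounded with coherent cohomology. Its pull-back to $T_{t_0}\times A$ is
$R(\varphi_{t_0})_*K^{-1}_{\tilde X_{t_0}}$, because $t-t_0$ is not a zero divisor on the source or the target of
$\Phi$. For fixed $\gamma$ the maps $j_\gamma:\C/\Z\to T_t$ depend holomorphically on $t$. By
Lemma \ref{lemmanu}(a) the set $I(X_t,\varphi_t)$ is constant on $D'$. Thus $I(X_t)$ is locally constant on $D$,
hence constant.
\end{proof}

\section{Construction of the K\"ahler structures}

We keep the bundle $V\simeq B\times\C^r$ of Lemma \ref{lemmabundle} and give it the standard hermitian metric of
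$\C^r$. Let $d+\theta$ be its Chern connection. We denote by $\omega_E$, $\omega_A$ and $\omega_B$ the standard flat
K\"ahler forms, and by $\omega_{FS}$ the Fubini-Study form in the class of $\sO_{\PP^{r-1}}(1)$.

We recall the coupling construction (cf. \cite[Ch.6]{MS17}). For $t\in[0,1]$ the unitary connection $d+t\theta$
induces, by orthogonal projection, a connection on the tautological line bundle over $B\times\PP^{r-1}$.
Let $\eta_t$ be the first Chern form of the dual line bundle. The forms $\eta_t$ are closed and cohomologous, they
are invariant under $(\sigma,\rho)$, and $\eta_0=\omega_{FS}$. The form $\eta_1$ is the Chern form of the hermitian
holomorphic line bundle $\sO_{\PP(V)}(1)$, so it is of type $(1,1)$ on $\PP(V)$.

If we split the tangent space at $(b,[v])$ into its vertical part and its horizontal part for $d+t\theta$, then
\begin{equation} \label{coupling}
\eta_t=\omega_{FS}\oplus\beta_t .
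\end{equation}
Here $\beta_t$ is the two-form on $T_bB$ obtained by evaluating the curvature of $d+t\theta$ on the unit vector $v$.
By compactness we can fix an integer $\kappa\geq1$ such that
\begin{equation} \label{kappa}
|\beta_t(y,iy)|\leq\frac{\kappa}{2}\,\omega_B(y,iy)
\end{equation}
for all $t$, all $(b,[v])$ and all $y\in T_bB$.

Let $\tau$ be the translation by $\frac14$ on $E$. The automorphism $(\tau,\sigma,\rho)$ generates a free action of
$\Z/4$, and we set
$$
F:=(E\times A\times\PP^{r-1})/(\Z/4).
$$
This is a projective manifold of dimension $r+4$, so $n=r+5$ can be any sufficiently large integer. Let $\omega_F$
be the K\"ahler form induced by $\kappa\omega_E+\kappa\omega_A+\omega_{FS}$. Its class is rational.
Writing $x_3+ix_4$ for the coordinate on the first factor of $E \times A \times \PP^{r-1}$, we see that $M_\lambda$ is
the quotient of
$$
\big(\R^4/\Z^4\times A\times\PP^{r-1},\ \omega_\lambda+\kappa\omega_A+\omega_{FS}\big),\qquad
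\omega_\lambda:=\lambda\,dx_1\wedge dx_2+\kappa\,dx_3\wedge dx_4,
$$
by $(\tau,\sigma,\rho)$. In particular $\pi_1(M_\lambda)\simeq\Pi$.

\begin{lemma} \label{lemmatorus}
Let $a,b$ be coprime integers such that $\varepsilon:=a/\lambda+b/\kappa$ is positive, and set
$$
q_0:\R^4/\Z^4\to E,\qquad x\mapsto(x_1+x_3)+i(ax_2+bx_4).
$$
Then $q_0$ is surjective on $H_1(-,\Z)$. There is a linear complex structure making $\R^4/\Z^4$ into an abelian
surface $T$, such that $q_0$ is holomorphic, $\omega_\lambda$ is a K\"ahler form, and
$$
\omega_\lambda\geq\varepsilon^{-1}q_0^*\omega_E .
$$
\end{lemma}

\begin{proof}
The first assertion holds because $a$ and $b$ are coprime. We also write $q_0$ for the linear map $\R^4\to\C$. Set
$$
y_1:=(a/\lambda,\,0,\,b/\kappa,\,0),\qquad y_2:=(0,\,1/\lambda,\,0,\,1/\kappa).
$$
Then $\omega_\lambda(\cdot,y_2)={\rm Re}\,q_0$ and $\omega_\lambda(y_1,\cdot)={\rm Im}\,q_0$, and
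$$
q_0(y_1)=\varepsilon,\qquad q_0(y_2)=i\varepsilon,\qquad\omega_\lambda(y_1,y_2)=\varepsilon .
$$
So the plane $U$ spanned by $y_1$ and $y_2$ is symplectic, its orthogonal complement is $\ker q_0$, and
$\omega_\lambda=\varepsilon^{-1}q_0^*\omega_E$ on $U$.

Orient both planes by $\omega_\lambda$. The graphs of the orientation preserving isomorphisms $h:U\to\ker q_0$ form
a nonempty open subset of the Grassmannian. So we can choose $h$ such that its graph is a rational plane. Give $U$
the complex structure for which $q_0$ is complex linear, and give $\ker q_0$ the one for which $h$ is complex linear.
Both are positively oriented, so $\omega_\lambda$ is K\"ahler for their direct sum, and the inequality holds.
Finally $\ker q_0$ and the graph of $h$ are complementary rational complex lines. Hence $T$ is isogenous to a
product of elliptic curves.
\end{proof}

Let $L\subset\GG$ be the image of $H_1(E,\Z)$ under $\gamma\mapsto[E,W,\gamma]$. By
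Proposition \ref{propositioninjective} we have $L\simeq\Z^2$.

\begin{proposition} \label{propositionconstruction}
Let $m\geq1$ be an integer, and suppose that the group $\lambda^{-1}\Z+\kappa^{-1}\Z$ contains an element
$\varepsilon$ with $0<\varepsilon\leq1/(16\kappa m^2)$. Then there exists an admissible projective manifold $X_m$ with
a K\"ahler form $\omega_m$ such that
\begin{enumerate}[\rm (a)]
\item $(X_m,\omega_m)$ is symplectomorphic to $M_\lambda$;
\item $K_{X_m}+n[\omega_m]$ is a K\"ahler class;
\item $I(X_m)$ is the orbit of $4mL$.
\end{enumerate}
Manifolds obtained for different values of $m$ are not deformation equivalent.
\end{proposition}

\begin{proof}
{\em Step 1. The complex structure.}
Write $\varepsilon=a/\lambda+b/\kappa$. Dividing by the greatest common divisor only decreases $\varepsilon$, so we
can assume that $a$ and $b$ are coprime. Let $T$ and $q_0$ be given by Lemma \ref{lemmatorus}, and set
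$$
q:=4m\,q_0:T\to E,\qquad Q:=q\times\id_A:T\times A\to B .
$$
Since $q^*\omega_E=16m^2q_0^*\omega_E$, the assumption on $\varepsilon$ yields
\begin{equation} \label{room}
\omega_\lambda+\kappa\omega_A\geq\kappa\,Q^*\omega_B .
\end{equation}
The smooth manifold underlying $\PP(Q^*V)$ is $\R^4/\Z^4\times A\times\PP^{r-1}$. We have $q\circ\tau=q$, so by
Lemma \ref{lemmabundle}(b) the map $(\tau,\sigma,\rho)$ is a holomorphic automorphism of $\PP(Q^*V)$. The quotient
$$
X_m:=\PP(Q^*V)/(\Z/4)
$$
is a projective manifold with the same underlying smooth manifold as $M_\lambda$.

\smallskip
{\em Step 2. The symplectic form.}
For $t\in[0,1]$ consider the closed forms
$$
\omega^t:=\omega_\lambda+\kappa\omega_A+(Q\times\id)^*\eta_t .
$$
By \eqref{coupling}, the form $\omega^t$ is the direct sum of $\omega_{FS}$ on the vertical tangent space and of
$\omega_\lambda+\kappa\omega_A+Q^*\beta_t$ on the horizontal space of $d+tQ^*\theta$. Since $Q$ is holomorphic,
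\eqref{kappa} and \eqref{room} give
$$
(\omega_\lambda+\kappa\omega_A+Q^*\beta_t)(y,iy)\geq\tfrac12(\omega_\lambda+\kappa\omega_A)(y,iy)>0
$$
for every nonzero tangent vector $y$ of $T\times A$. So every $\omega^t$ is symplectic. For $t=1$ the connection is
the Chern connection of $Q^*V$, whose horizontal spaces are complex subspaces. Thus $\omega^1$ is a positive
$(1,1)$-form on $\PP(Q^*V)$.

The forms $\omega^t$ are invariant under $\Z/4$. They descend to a path of cohomologous symplectic forms, which
joins the form of $M_\lambda$ to a K\"ahler form $\omega_m$ on $X_m$. Moser's theorem gives (a).

Since $\det V$ is trivial, the anticanonical bundle of $\PP(Q^*V)$ is $\sO(r)$. So the class $K_{X_m}+n[\omega_m]$
is represented by the form induced by
$$
n\,\omega^1-r\,(Q\times\id)^*\eta_1=(n-r)\,\omega^1+r\,(\omega_\lambda+\kappa\omega_A).
$$
This form is K\"ahler because $n>r$, which proves (b).

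\smallskip
{\em Step 3. The deformation class.}
The projection $\varphi:\PP(Q^*V)\to T\times A$ makes $X_m$ admissible, and $R\varphi_*\sO(r)=Q^*W$.
By Lemma \ref{lemmanu}(b) we have
$$
I(X_m,\varphi)=\{\,[E,W,q_*\gamma]\mid\gamma\in H_1(T,\Z)\,\}=4mL ,
$$
which is (c). Suppose now that $X_m$ and $X_{m'}$ are deformation equivalent. By
Proposition \ref{propositiondeformation} there is a $g\in\GL_4(\Z[i])$ with $gL=(m'/m)L$ in the $\Q$-vector space
$\GG$. Then \eqref{orderfour} gives $L=(m'/m)^4L$. Since $L\simeq\Z^2$, this forces $m=m'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremexamples}]
If $\lambda$ is irrational, the group $\lambda^{-1}\Z+\kappa^{-1}\Z$ is dense in $\R$. So
Proposition \ref{propositionconstruction} applies to every $m\geq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theoremmain}]
For irrational $\lambda$ we transport the complex structures of the $X_m$ to $M_\lambda$ by the symplectomorphisms of
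Theorem \ref{theoremexamples}.

If $\lambda$ is rational, a fixed multiple of the symplectic class is integral. For every K\"ahler structure it is
the class of an ample line bundle. The Chern classes of the tangent bundle are determined by the symplectic form,
so by Riemann-Roch all these polarised manifolds have the same Hilbert polynomial. By \cite{Mat72} they all occur
in one smooth projective family over a base of finite type. Such a base has finitely many connected components.
\end{proof}

\begin{remark}
The class $[\omega_m]$ in Theorem \ref{theoremexamples} is not the class of an $\R$-divisor. Otherwise, $\lambda$ being
irrational, both $dx_1\wedge dx_2$ and $dx_3\wedge dx_4$ would be of type $(1,1)$ on $T$. The two coordinate planes
would then be complex lines, on which $q_0$ has to preserve the orientation. This gives $a,b>0$, hence
$\varepsilon>1/\kappa$, a contradiction.
\end{remark}

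\begin{remark}
Finiteness in the rational case is not locally uniform in $\lambda$. If $\lambda=p/p'$ in lowest terms, the group
$\lambda^{-1}\Z+\kappa^{-1}\Z$ is generated by $\gcd(p,\kappa)/(p\kappa)\leq1/p$. By
Proposition \ref{propositionconstruction}, the manifold $M_\lambda$ then carries at least
$\lfloor\sqrt{p/(16\kappa)}\rfloor$ deformation classes of K\"ahler structures.
\end{remark}

\end{document}
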